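\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\eps}{\varepsilon}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cU}{\mathcal U}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\begin{document}

\title[The relaxation of ideal MHD]{The relaxation of ideal MHD:\\ magnetic helicity is the only obstruction}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{35Q35, 76W05, 35D30}
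\keywords{Magnetohydrodynamics, convex integration, magnetic helicity, Taylor relaxation}

\begin{abstract}
Faraco, Lindberg and Sz\'ekelyhidi relaxed ideal magnetohydrodynamics by replacing Ohm's law with the constraint $B\cdot E=0$, and lifted piecewise constant solutions of the relaxed system to weak solutions. We remove the restriction to piecewise constant fields and determine the weak limits of bounded weak solutions. Under a uniform $L^\infty$ bound the only constraint beyond the averaged equations is $B\cdot E=0$. Under an energy bound it is the conservation of total magnetic helicity, and no energy is lost in the approximation. In particular, any two bounded states with zero mean and equal magnetic helicity are joined by a bounded weak solution, and a dense set of data relaxes to the Taylor state in finite time with non-increasing energy.
\end{abstract}

\maketitle

\section{Introduction}

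We study the macroscopic behaviour of weak solutions of ideal incompressible magnetohydrodynamics (MHD),
\begin{equation}\label{e:MHD}
\begin{split}
\partial_tu+\dv(u\otimes u-B\otimes B)+\nabla p&=0,\\
\partial_tB+\curl(B\times u)&=0,\\
\dv u=\dv B&=0,
\end{split}
\end{equation}
on $\T^3=\R^3/\Z^3$. Weak solutions serve as a model of turbulent plasmas, and their weak limits describe what is left of such a flow after coarse-graining. We ask which fields arise as weak limits. Faraco, Lindberg and Sz\'ekelyhidi \cite{FLS24} proposed an answer and supported it with a lifting theorem for piecewise constant fields. Our aim is to treat arbitrary fields.

\subsection{Weak solutions}

We write $z=(u,B)$ and $V=(u,B,S,E)$, where $S$ is a symmetric matrix and $E$ is the electric field. The linear part of \eqref{e:MHD} consists of the momentum balance and the Faraday-Maxwell system,
\begin{subequations}\label{e:L}
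\begin{align}
\partial_tu+\dv S&=0,\qquad \dv u=0,\label{e:mom}\\
\partial_tB+\curl E&=0,\qquad \dv B=0.\label{e:Far}
\end{align}
\end{subequations}
Given a pressure $p$, we measure the failure of the constitutive relations by
\[
R=S-u\otimes u+B\otimes B-p\,\Id,\qquad F=E-B\times u,\qquad D(V)=|R|+|F|.
\]
A solution of \eqref{e:L} is \emph{exact} if $D(V)=0$ for some $p$. In that case $z$ is a weak solution of \eqref{e:MHD}.

\subsection{Conserved quantities}

Smooth solutions conserve the energy, the cross helicity and, when $B$ has zero mean, the magnetic helicity:
\[
\cE(z)=\frac12\int_{\T^3}|z|^2,\qquad \mathcal W(z)=\int_{\T^3}u\cdot B,\qquad \cH(B)=\int_{\T^3}A\cdot B,\quad A=\curl^{-1}B.
\]
Mollification shows that bounded solutions of \eqref{e:Far} satisfy
\begin{equation}\label{e:dH}
\frac{d}{dt}\cH(B)=-2\int_{\T^3}B\cdot E\,dx.
\end{equation}
Hence bounded weak solutions conserve $\cH$. In fact $z\in L^3$ is enough \cite{KL07}, while $L^\infty_tL^2_x$ \cite{BBV20} and $L^\infty_tL^{3,\infty}_x$ \cite{FLS24} are not.

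The other two quantities are conserved above the H\"older exponent $1/3$ \cite{CKS97}. Bounded solutions which do not conserve them were built in \cite{FLS21} with $\cH=0$ and in \cite{FLS24} with $\cH\ne0$. Enciso, Pe\~nafiel-Tom\'as and Peralta-Salas \cite{EPP25} found H\"older continuous examples with $\cH\neq0$, and Giardi and Sz\'ekelyhidi \cite{GS26a,GS26b} have reached every exponent below $1/3$. The H\"older schemes solve the induction equation exactly at each stage. They therefore do not address coarse-grained fields with a nonzero electromotive force $F$, which are our subject.

\subsection{Woltjer-Taylor relaxation}

One has $\cE(z)\ge\pi|\cH(B)|$, with equality exactly when $u=0$ and $\curl B=\pm2\pi B$ (see \cite{AK98}). We call these minimisers \emph{Taylor states}. The theory of Woltjer \cite{Wol58} and Taylor \cite{Tay74} predicts that a turbulent plasma settles in such a state. It rests on two hypotheses: the total magnetic helicity survives turbulent reconnection, and no other topological invariant does. The first was proved for ideal limits of Leray-Hopf solutions in \cite{FL20}. We prove a version of the second for bounded weak solutions. For the kinematic dynamo equation, solutions tending to Beltrami fields were constructed in \cite{DFLM26}, in a class where $\cH$ need not be conserved.

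\subsection{Relaxation}

Identify $(B,E)$ with the $2$-form
\[
\omega=B_1\,dx_2\wedge dx_3+B_2\,dx_3\wedge dx_1+B_3\,dx_1\wedge dx_2+\textstyle\sum_iE_i\,dx_i\wedge dt.
\]
Then \eqref{e:Far} says $d\omega=0$, and $\omega\wedge\omega=2B\cdot E\,dx\wedge dt$. By compensated compactness \cite{Tar05}, the identity $B\cdot E=0$ passes to weak$^*$ limits of uniformly bounded solutions. Following \cite{FLS24}, we call a solution of \eqref{e:L} \emph{relaxed} if $z\in L^\infty_tL^2_x$, $S,E\in L^\infty_tL^1_x$ and $B\cdot E=0$ a.e. The main theorem of \cite{FLS24} lifts relaxed solutions $(0,\bar B,0,\bar E)$ to exact ones with prescribed $|u\pm B|$, provided that $\bar B$ and $\bar E$ are piecewise constant. This hypothesis cannot be removed by the usual approximation arguments, since they destroy the nonlinear constraint.

If only the energy is bounded, the natural limits are different. Let $\cN$ be the linear map on symmetric $6\times6$ matrices with
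\[
\cN(z\otimes z)=(u\otimes u-B\otimes B,\ B\times u).
\]
We call $z$ a \emph{subsolution with energy at most $e$} if there are a distribution $p$ and a weakly$^*$ measurable family $\Gamma(t)$ of positive semidefinite matrix-valued measures on $\T^3$ such that \eqref{e:L} holds with
\begin{equation}\label{e:sub}
(S-p\,\Id,E)=\cN(z\otimes z+\Gamma),\qquad \cE(z(t))+\frac12\int_{\T^3}\tr\Gamma(t)\le e(t)\quad\text{for a.e. }t.
\end{equation}

\subsection{Main results}

We use the following conventions.
\begin{itemize}
\item \textbf{Time slices.} We take the representative of $z$ in $C_w=C([0,T];L^2_{\rm weak})$. Its \emph{data} are $z(0)$ and $z(T)$.
\item \textbf{Means.} $L^2_\sigma$ is the space of pairs of solenoidal $L^2$ fields with zero mean. Statements about $\cH$ refer to the case where $B$ has zero mean.
\item \textbf{Piecewise constant fields.} These are the fields which are locally constant on an open set of full measure.
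\item \textbf{Boundary values.} Two solutions of \eqref{e:Far} in $Q\subset\R^4$ have the same boundary values if their difference, extended by zero, solves \eqref{e:Far} in $\R^4$.
\end{itemize}

The first theorem turns an integral condition into a pointwise one. The integral condition is necessary, by Lemma \ref{l:bv} below.

\begin{theorem}\label{t:Far}
Let $Q\subset\R^4$ be an open cube and let $\bar B,\bar E\in L^\infty(Q)$ solve \eqref{e:Far} with $\int_Q\bar B\cdot\bar E=0$. Then there is a piecewise constant solution $(B,E)$ with the same boundary values such that
\[
B\cdot E=0\ \text{ a.e.},\qquad \|(B,E)\|_{L^\infty}\le C\|(\bar B,\bar E)\|_{L^\infty},
\]
where $C$ is an absolute constant.
\end{theorem}

The proof, in Section \ref{s:Far}, is topological. It leads to the general lifting theorem, which we prove in Section \ref{s:lift}.

\begin{theorem}\label{t:lift}
There is an absolute constant $M_0$ for which the following holds. Let $Q\subset\T^3\times(0,T)$ be open and of full measure, let $\zeta_\pm\in L^\infty_tL^2_x$ be positive and continuous in $Q$, and let $\bar V$ be a relaxed solution. Assume that either
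\begin{enumerate}
\item[(i)] $p=0$, the fields $\bar u,\bar S$ are continuous in $Q$, and
\[
M_0(|\bar u|^2+|\bar B|^2+|\bar S|+|\bar E|)\le\min\{\zeta_+^2,\zeta_-^2\}\quad\text{a.e.; or}
\]
\item[(ii)] $p$ is bounded and continuous, $\bar V$ is smooth in $Q$, and
\[
|\bar u\pm\bar B|+15\,D(\bar V)^{1/2}<\zeta_\pm\quad\text{in }Q.
\]
\end{enumerate}
Then there are exact solutions $V_k$ with pressure $p$ and with the data of $\bar V$ such that
\[
|u_k\pm B_k|=\zeta_\pm\ \text{ a.e.},\qquad \cH(B_k(t))=\cH(\bar B(t))\ \text{ for all }t,
\]
$V_k\rightharpoonup\bar V$ in $L^1$, and $z_k\to\bar z$ in $C_w$.
\end{theorem}

For $\bar u=0$ and $\bar S=0$, case (i) is the main theorem of \cite{FLS24} with merely measurable $\bar B,\bar E$. It identifies the relaxation in $L^\infty$, and it shows that the means and $\cH$ are the only invariants of bounded weak solutions.

\begin{corollary}\label{c:closure}
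A field $\bar V\in L^\infty(\T^3\times(0,T))$ is the weak$^*$ limit of a uniformly bounded sequence of exact solutions if and only if it is a relaxed solution. The exact solutions can be chosen with the data of $\bar V$.
\end{corollary}

\begin{corollary}\label{c:connect}
Let $z_0,z_1\in L^\infty(\T^3)$ be pairs of solenoidal fields and let $T>0$. There is a bounded weak solution of \eqref{e:MHD} with $z(0)=z_0$ and $z(T)=z_1$ if and only if $\int z_0=\int z_1$ and, in case $\int B_0=0$, also $\cH(B_0)=\cH(B_1)$.
\end{corollary}

In particular every bounded datum has a global bounded weak solution; compare \cite{Wie11} for the Euler equations. Next, \cite{FLS24} prescribes all three quantities under the condition $e-|w|>M|h|$, with an unspecified $M$. Case (ii) gives the optimal constant.

\begin{corollary}\label{c:sharp}
Let $h\in\R$ and $e,w\in C([0,T])$ satisfy $e-|w|>\pi|h|$. Then some bounded weak solution has $(\cE,\mathcal W,\cH)=(e(t),w(t),h)$ for a.e.\ $t$. The constant $\pi$ cannot be lowered.
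\end{corollary}

Theorem \ref{t:lift} loses a constant factor in the energy, and it assumes the local constraint $\bar B\cdot\bar E=0$. In the energy topology both restrictions disappear.

\begin{theorem}\label{t:energy}
Let $e\in C([0,T])$ and let $\bar z\in C_w$ take values in $L^2_\sigma$. The following are equivalent.
\begin{enumerate}
\item[(a)] There are bounded weak solutions $z_k$ of \eqref{e:MHD} with zero mean such that $z_k\to\bar z$ in $C_w$ and $\cE(z_k)\to e$ in $L^\infty(0,T)$.
\item[(b)] $\bar z$ is a subsolution with energy at most $e$, and $\cH(\bar B)$ is constant in time.
\end{enumerate}
\end{theorem}

The $z_k$ need not be bounded uniformly in $k$. The theorem, proved in Section \ref{s:energy}, is an MHD counterpart of the generation of measure-valued Euler flows by weak solutions \cite{SW12}. It yields Woltjer-Taylor relaxation together with the energy inequality.

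\begin{corollary}\label{c:Taylor}
Let $z_*$ be a Taylor state with magnetic helicity $h$. For a dense set of initial data in $\{z\in L^2_\sigma:\cH(B)=h\}$ there is a bounded weak solution on $[0,\infty)$ such that $z(t)=z_*$ for all large $t$ and
\[
\cE(z(t))\le\cE(z(s))\quad\text{for $s=0$ and a.e.\ $s>0$, and all $t>s$.}
\]
\end{corollary}

This cannot hold for all data, by weak-strong uniqueness at any other smooth steady state. The corollaries are proved in Section \ref{s:cor}. We make no claim of regularity beyond boundedness. Nor do we compute the exact pointwise hull for given $\zeta_\pm$; see \cite{FK25} for estimates on it.

\section{Orthogonal solutions of the Faraday-Maxwell system}\label{s:Far}

In this section we prove Theorem \ref{t:Far}. The pullback of a $2$-form on $S^3$ has vanishing square, so we replace the given form by multiples of such pullbacks. These carry quantised flux and helicity, and we let the quantum tend to zero at $\partial Q$.

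Sphere-valued Clebsch variables go back to \cite{KM80}, and were used to approximate vector fields in \cite{CKPS17}. Controlling an obstruction by rounding a real cochain is an idea from quantitative homotopy theory \cite{CDMW18,Man19}. A related multiscale construction for maps $S^3\to S^2$ appears in \cite{Ber18}.

\subsection{Boundary values}

Write $y=(x,t)$ and $\rho(y)=\dist(y,\partial Q)$.

\begin{lemma}\label{l:bv}
Let $\omega,\omega'$ be bounded closed $2$-forms in a cube $Q$.
\begin{enumerate}
\item[(a)] If $\omega'-\omega=d\beta$ with $|\beta|\le C\rho$, they have the same boundary values.
\item[(b)] If they have the same boundary values, then they have the same mean and $\int_Q\omega'\wedge\omega'=\int_Q\omega\wedge\omega$.
\item[(c)] Some smooth closed form in $Q$, bounded by $C\|\omega\|_{L^\infty}$, has the boundary values of $\omega$.
\end{enumerate}
\end{lemma}

\begin{proof}
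(a) Let $\chi_\eps=\min\{1,(\rho/\eps-1)_+\}$. Then $d(\chi_\eps\beta)\to1_Q(\omega'-\omega)$ boundedly a.e.

(b) By dilation and mollification, $\omega'-\omega$ is an $L^2$ limit of smooth closed forms with compact support in $Q$. These have compactly supported primitives. Hence $\int_Q(\omega'-\omega)\wedge\kappa=0$ for every bounded closed $\kappa$. Take $\kappa$ constant, or $\kappa=\omega'+\omega$.

(c) Let $\tilde\rho\sim\rho$ be smooth in $Q$ with $|\nabla\tilde\rho|\le1/2$, and put $\Phi_v(y)=y+\tilde\rho(y)v$ for $|v|\le1$. The average of $\Phi_v^*\omega$ against a mollifier in $v$ is smooth, closed and bounded by $C\|\omega\|_{L^\infty}$. The homotopy formula
$\Phi_v^*\omega-\omega=d\int_0^1\tilde\rho\,\Phi_{sv}^*(\iota_v\omega)\,ds$
shows that (a) applies.
\end{proof}

Triangulating the dyadic Whitney cubes of $Q$ gives a locally finite triangulation of $Q$. Its $4$-simplices fall into finitely many similarity classes, and each has diameter comparable to its distance from $\partial Q$. By first subdividing the large cubes we also get triangulations of arbitrarily small mesh.

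\begin{lemma}\label{l:Clebsch}
Let $\omega=d\varphi_1\wedge d\varphi_2$ with $\varphi_i\in C^\infty(\overline Q)$. Then $\omega$ is a uniform limit of piecewise constant closed forms $\omega'$ with the same boundary values and $\omega'\wedge\omega'=0$.
\end{lemma}

\begin{proof}
Let $\varphi_i'$ be the piecewise affine interpolant of $\varphi_i$ on such a triangulation of small mesh, and put $\omega'=d\varphi_1'\wedge d\varphi_2'$. Then
$\omega'-\omega=d[(\varphi_1'-\varphi_1)d\varphi_2'-(\varphi_2'-\varphi_2)d\varphi_1]$,
and Lemma \ref{l:bv}(a) applies.
\end{proof}

\subsection{Maps into the sphere}

By scaling and Lemma \ref{l:bv}, we may assume in Theorem \ref{t:Far} that $Q=(-1,1)^4$ and that the given form satisfies
\[
\omega=d\alpha,\qquad \alpha\in C^\infty(Q),\qquad |\omega|\le1,\qquad \int_Q\omega\wedge\omega=0.
\]
Fix the Whitney triangulation. For a closed simplex $\sigma$ of any dimension, let $\rho_\sigma=\min_\sigma\rho$, let $\ell_\sigma$ be the largest power of $2$ not exceeding $\rho_\sigma$, and let $q_\sigma=\ell_\sigma^2$. If $\tau$ is a face of $\sigma$, then $q_\tau/q_\sigma$ is a bounded positive integer. Integrating $\alpha$ along rays from a vertex of $\sigma$ gives a smooth function $\chi_\sigma$ with
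\begin{equation}\label{e:gauge}
|\alpha-d\chi_\sigma|\le C\ell_\sigma\quad\text{on }\sigma.
\end{equation}

On $S^3=\{(r_1e^{i\vartheta_1},r_2e^{i\vartheta_2}):r_1^2+r_2^2=1\}$ let $\theta=r_1^2d\vartheta_1+r_2^2d\vartheta_2$, so that $\int_{S^3}\theta\wedge d\theta=4\pi^2$. Let $g_n:S^3\to S^3$ multiply both angles by $n$. This map is $n$-Lipschitz, has degree $n^2$, and $g_m\circ g_n=g_{mn}$. For Lipschitz $\psi$ with values in $S^3$ and Lipschitz real $\chi$,
\[
(g_n\circ\psi)^*\theta=n\,\psi^*\theta,\qquad g_n(e^{i\chi}\psi)=e^{in\chi}g_n(\psi),\qquad (e^{i\chi}\psi)^*\theta=\psi^*\theta+d\chi.
\]

We need one extension property. \emph{A null-homotopic $L$-Lipschitz map from the boundary of a standard simplex to $S^3$ has a $C(L)$-Lipschitz extension which is smooth in the interior.} Indeed, by Arzel\`a-Ascoli each such map is uniformly close to one of finitely many. Join it to that one by geodesics in a collar, and use a fixed extension inside. Then mollify at a scale which is small compared with the distance to the boundary, and project to $S^3$.

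\begin{proposition}\label{p:maps}
There are maps $\psi_\sigma:\sigma\to S^3$, one for each simplex, such that
\begin{gather}
\psi_\sigma|_\tau=g_{q_\tau/q_\sigma}\circ\psi_\tau\quad\text{whenever }\tau\subset\sigma,\label{e:compat}\\
\tilde\psi_\sigma:=e^{-i\chi_\sigma/q_\sigma}\psi_\sigma\quad\text{is $C/\ell_\sigma$-Lipschitz},\label{e:Lip}
\end{gather}
and $\psi_\sigma$ is smooth in the interior of $\sigma$ when $\dim\sigma=4$.
\end{proposition}

Wherever such maps are defined, we put $\alpha'=q_\sigma\psi_\sigma^*\theta$ and $\omega'=q_\sigma\psi_\sigma^*d\theta$ on $\sigma$. By \eqref{e:compat} these forms are compatible with restriction to faces. Since $\alpha'=q_\sigma\tilde\psi_\sigma^*\theta+d\chi_\sigma$, the bounds \eqref{e:gauge} and \eqref{e:Lip} give
\begin{equation}\label{e:close}
|\alpha'-\alpha|\le C\ell_\sigma,\qquad|\omega'|\le C\qquad\text{as forms on }\sigma.
\end{equation}

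\begin{proof}
\emph{Step 1: the $3$-skeleton.} Choose any values at the vertices and proceed by induction on the dimension. Condition \eqref{e:compat} defines $\psi_\sigma$ consistently on $\partial\sigma$. On a face $\tau$,
\[
\tilde\psi_\sigma=g_{q_\tau/q_\sigma}\bigl(e^{i(\chi_\tau-\chi_\sigma)/q_\tau}\tilde\psi_\tau\bigr),
\]
which is $C/\ell_\sigma$-Lipschitz by \eqref{e:gauge}. If $\dim\sigma\le3$, the map $\tilde\psi_\sigma|_{\partial\sigma}$ is null-homotopic and we extend it. For an oriented $4$-simplex the obstruction is
\[
k(\sigma):=4\pi^2q_\sigma^2\deg(\psi_\sigma|_{\partial\sigma})=\int_{\partial\sigma}\alpha'\wedge\omega'.
\]
We use real simplicial cochains with arbitrary support, and write $\delta$ for the coboundary. Call a cochain \emph{quantised} if its value on each simplex $\tau$ lies in $4\pi^2q_\tau^2\Z$. Then $k$ is quantised, and $\delta$ maps quantised cochains to quantised cochains.

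\emph{Step 2: $k=\delta c$ with $|c(\tau)|\le Cq_\tau^2$.} Stokes' theorem gives
\[
k(\sigma)=\int_\sigma\omega\wedge\omega+\int_{\partial\sigma}(\alpha'-\alpha)\wedge(\omega'+\omega).
\]
Fix a generic $y_0$ with $\rho(y_0)\ge1/2$. For an oriented $3$-simplex $\tau$ and a.e.\ $y$, let $n_\tau(y)\in\{0,\pm1\}$ be the intersection number of $\tau$ with the segment from $y$ to $y_0$. We choose signs so that $n_{\partial\sigma}(y)=1_\sigma(y)-1_\sigma(y_0)$. Put
\[
c(\tau)=\int_Qn_\tau\,\omega\wedge\omega+\int_\tau(\alpha'-\alpha)\wedge(\omega'+\omega).
\]
Then $\delta c=k$, because $\int_Q\omega\wedge\omega=0$. If the segment meets $\tau$ at $y'$, the concavity of $\rho$ gives $|y-y'|\le C\rho(y')\le C\ell_\tau$. So $n_\tau$ is supported in a set of measure at most $C\ell_\tau^4$. Together with \eqref{e:close} this yields $|c(\tau)|\le C\ell_\tau^4=Cq_\tau^2$.

\emph{Step 3: $k=\delta m_0$ with $m_0$ quantised.} For a $4$-simplex $\sigma$, concavity gives a vertex $v$ with $\rho(v)=\rho_\sigma$. As $\rho$ has no local minimum, some $4$-simplex $\sigma'\ni v$ has $\rho_{\sigma'}<\rho_\sigma$. Walk from $\sigma$ to $\sigma'$ across $3$-faces containing $v$, and repeat from $\sigma'$. By local finiteness this walk leaves every compact set, and each face $\tau$ that it crosses has $\rho_\tau\le\rho_\sigma$. Counting crossings with signs gives an integer $3$-cochain $e_\sigma$ such that $\delta e_\sigma$ equals $1$ on $\sigma$ and $0$ on the other $4$-simplices. Put $m_0=\sum_\sigma k(\sigma)e_\sigma$. On a given $\tau$ only the finitely many $\sigma$ with $\rho_\sigma\ge\rho_\tau$ contribute, and for these $q_\sigma\in q_\tau\Z$. Thus $m_0$ is well defined and quantised, and $\delta m_0=k$.

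\emph{Step 4: rounding.} Since $Q$ is contractible, the cocycle $c-m_0$ equals $\delta a$ for a real $2$-cochain $a$. Let $a'$ be a nearest quantised cochain and put $m=m_0+\delta a'$. Then $m$ is quantised and $\delta m=k$. Moreover $m-c=\delta(a'-a)$, so $|m(\tau)|\le Cq_\tau^2$.

On each $3$-simplex $\tau$, deform $\tilde\psi_\tau$ relative to $\partial\tau$ so that it is constant on a central ball of radius $\sim\ell_\tau$. On this ball insert a map of degree $-m(\tau)/(4\pi^2q_\tau^2)$ with the same constant boundary value. These degrees are bounded, so \eqref{e:Lip} persists with a larger absolute constant. The obstruction becomes $k-\delta m=0$, and we extend over the $4$-simplices.
\end{proof}

\subsection{Proof of Theorem \ref{t:Far}}

Near a point of $Q$, let $q$ be the smallest $q_\sigma$ among the $4$-simplices containing it. The maps $g_{q_\sigma/q}\circ\psi_\sigma$ glue to a Lipschitz map $\psi$ with $\alpha'=q\psi^*\theta$. Hence $\omega'=d\alpha'$ in $Q$ in the sense of distributions. By \eqref{e:close} and Lemma \ref{l:bv}(a), $\omega'$ is bounded by $C$ and has the boundary values of $\omega$.

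The form $d\theta$ is the pullback of an area form under the Hopf map $S^3\to S^2$. Inside each $4$-simplex, $\omega'$ is therefore locally of the form $d\varphi_1\wedge d\varphi_2$ with smooth $\varphi_i$. Cover almost all of $Q$ by disjoint cubes on which this holds, and apply Lemma \ref{l:Clebsch} in each. \qed

\begin{remark}\label{r:box}
Rescaling time, we can use Theorem \ref{t:Far} on a box with spatial side $r$ and duration $r/\lambda$. It then increases $\|B\|_{L^\infty}+\lambda^{-1}\|E\|_{L^\infty}$ by at most an absolute factor.
\end{remark}

\section{Proof of Theorem \ref{t:lift}}\label{s:lift}

Theorem \ref{t:Far} reduces the problem to piecewise constant $(B,E)$. From there we use the Baire category method of \cite{DLS09}, with waves that preserve $\omega\wedge\omega=0$ as in \cite{FLS21}. We give the argument in full because case (ii) is not covered by the hull estimate of \cite{FLS24}.

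\subsection{Localised waves}

Let $\cM=\{V:B\cdot E=0\}$ and $\cM^*=\cM\cap\{B\ne0\}$. A \emph{wave segment} is a segment in $\cM$ whose direction $\hat V$ satisfies
\[
\hat u\cdot\xi_x=0,\qquad\xi_t\hat u+\hat S\xi_x=0,\qquad\xi\wedge\hat\omega=0
\]
for some $\xi=(\xi_x,\xi_t)$ with $\xi_x\ne0$.

Normalise $|\xi_x|=1$. The matrix $\hat S+\xi_t(\hat u\otimes\xi_x+\xi_x\otimes\hat u)$ annihilates $\xi_x$, so it equals $\sum_{i=1}^2c_ie_i\otimes e_i$ with $e_i\perp\xi_x$. Put $\nabla_i=e_i\partial_{\xi_x}-\xi_x\partial_{e_i}$ and
\begin{gather*}
\Sigma\phi=\hat u\otimes\nabla\phi+\nabla\phi\otimes\hat u-2(\hat u\cdot\nabla\phi)\Id,\\
P(\partial)\phi=\Bigl(\dv\Sigma\phi,\ -\partial_t\Sigma\phi+\sum_ic_i(\nabla_i\otimes\nabla_i)\phi\Bigr).
\end{gather*}
Then $P(\partial)\phi$ solves \eqref{e:mom} for every scalar $\phi$. The symbol $P$ is homogeneous of degree two, and $P(\xi)=(\hat u,\hat S)$.

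\begin{lemma}\label{l:wave}
Let $V_0$ be an interior point of a wave segment $[V_1,V_2]$, let $Q'$ be a cube and let $\eps>0$. There are solutions $W_n\overset{*}{\rightharpoonup}0$ of \eqref{e:L}, compactly supported in $Q'$, with smooth $(u,S)$ and piecewise constant $(B,E)$, with the following properties. The values of $V_0+W_n$ lie in $\cM$ and within $\eps$ of $[V_1,V_2]$. Outside a set of measure $\eps|Q'|$ they lie within $\eps$ of $\{V_1,V_2\}$.
\end{lemma}

\begin{proof}
Write $V_i=V_0+s_i\hat V$ with $s_1<0<s_2$. We have $\omega_0\wedge\omega_0=\omega_0\wedge\hat\omega=\hat\omega\wedge\hat\omega=0$. If $\hat\omega\ne0$, there is therefore a covector $\eta\ne0$ with $\eta\wedge\omega_0=\eta\wedge\hat\omega=0$. Move $\xi$ slightly within the plane $\{\xi\wedge\hat\omega=0\}$ so that it is not parallel to $\eta$, and scale $\eta$ so that $\hat\omega=\xi\wedge\eta$. Keeping $P$ fixed, this changes $P(\xi)$ as little as we like. If $\hat\omega=0$, take $\eta=0$.

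Let $g$ be smooth and periodic with $g''\in[s_1,s_2]$, and with $g''\in\{s_1,s_2\}$ on most of a period. Let $\chi\in C_c^\infty(Q';[0,1])$ equal $1$ on most of $Q'$. Let $f_n$ be piecewise affine, compactly supported in $Q'$, and within $1/n$ of $n^{-1}\chi g'(n\xi\cdot y)$ in $W^{1,\infty}$. Define $W_n$ to have fluid part $P(\partial)[n^{-2}\chi g(n\xi\cdot y)]$ and Faraday form $df_n\wedge\eta$. Then $(\omega_0+df_n\wedge\eta)^2=0$ and $W_n=\chi g''(n\xi\cdot y)(P(\xi),\hat\omega)+O(1/n)$.
\end{proof}

For $\mathcal A\subset Q\times\cM^*$, let $\mathcal A^{(1)}$ consist of $\mathcal A$ and of all $(y,V)$ such that $V$ lies on a wave segment $[V_1,V_2]\subset\cM^*$ with $(y,V_i)\in\mathcal A$. Put $\mathcal A^{(n+1)}=(\mathcal A^{(n)})^{(1)}$. Openness is always understood relative to $Q\times\cM$.

\begin{lemma}\label{l:open}
If $\mathcal A$ is open, so is $\mathcal A^{(1)}$.
\end{lemma}

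\begin{proof}
Let $V_i=V+s_i\hat V$ be as in the definition, and let $V'\in\cM$ be close to $V$. The group $GL_4$ acts transitively on nonzero $2$-forms of square zero, so $\omega'=g^*\omega$ with $g$ close to the identity. Put $\hat V'=(P(g^*\xi),g^*\hat\omega)$. The points $V'+s_i\hat V'$ are close to $V_i$ and bound a wave segment in $\cM^*$.
\end{proof}

\subsection{Splitting a state}

\begin{lemma}\label{l:split}
Fix $p\in\R$ and let $V\in\cM$ satisfy $|u\pm B|+15D(V)^{1/2}<r_\pm$. By finitely many successive splittings along wave segments, $V$ decomposes into states with $D=0$ and $|u\pm B|=r_\pm$. If $B\ne0$, all the segments lie in $\cM^*$.
\end{lemma}

\begin{proof}
Suppose that $v,b,B$ are linearly dependent and that $b\cdot F=0$. Put
\[
\hat V=(v,\ b,\ u\otimes v+v\otimes u-B\otimes b-b\otimes B,\ B\times v+b\times u).
\]
This is a wave direction: take $\xi_x\perp v,b,B$ and $\xi_t=-u\cdot\xi_x$. At $V+s\hat V$ the defects are
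\[
R-s^2(v\otimes v-b\otimes b),\qquad F-s^2\,b\times v.
\]
The second is orthogonal to $B+sb$, so the whole line lies in $\cM$.

Let $d=D(V)^{1/2}$. If $d>0$, we perform the following splittings with $s=\pm1$, each on all states produced by the previous one.
\begin{enumerate}
\item Take $v=b\perp B,F$ with $|b|=5d$. The defects are unchanged, $|B|$ is smallest at $s=0$, and the endpoints have $|B|\ge5d$.
\item Take $b=dB/|B|$ and $v=F\times b/d^2$. Then $|v|\le d$, and the endpoints have $F=0$ and $|R|\le3d^2$.
\item Diagonalise $R=\sum\lambda_ie_i\otimes e_i$. For $i=1,2,3$ take $(v,b)=(\sqrt{\lambda_i}e_i,0)$ or $(0,\sqrt{-\lambda_i}e_i)$, according to the sign of $\lambda_i$. This achieves $D=0$, and moves $B$ and $u\pm B$ by at most $3d$ in total.
\end{enumerate}
During (2) and (3) we have $|B|\ge d$. Altogether $u\pm B$ has moved by at most $15d$.

Finally take $v=b\perp B$ with $b\neq0$. Along this line $D=0$, $u-B$ is fixed and $|B|$ is smallest at $s=0$. Split to the two points where $|u+B|=r_+$. Then do the same with $v=-b$ to achieve $|u-B|=r_-$.
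\end{proof}

Put $J(y,V)=\frac12(\zeta_+^2+\zeta_-^2)(y)-|z|^2$ and define the open sets
\begin{gather*}
\cO=\{(y,V)\in Q\times\cM:\ |u\pm B|+15D(V)^{1/2}<\zeta_\pm(y)\},\qquad\cO^*=\cO\cap\{B\ne0\},\\
\cO_\eta=\cO^*\cap\{J<\eta\},\qquad\cU^*=\bigcup_n(\cO^*)^{(n)},\qquad\cU=\cO\cup\cU^*.
\end{gather*}
Lemma \ref{l:split}, with $r_\pm$ slightly below $\zeta_\pm(y)$, shows that
\begin{equation}\label{e:hull}
\cU^*=\bigcup_n\cO_\eta^{(n)}\qquad\text{for every }\eta>0.
\end{equation}
It also shows that each state in $\cU$ is an average of states with $D=0$ and $|u\pm B|<\zeta_\pm$. The covariance of $z$ in this average has trace at most $J$, and its image under $\cN$ is $(R,F)$. Hence
\begin{equation}\label{e:DJ}
|u\pm B|<\zeta_\pm\quad\text{and}\quad D\le CJ\qquad\text{on }\cU.
\end{equation}

\subsection{Reduction to piecewise constant fields}

For fixed large $C$, the solutions of \eqref{e:L} with $|z|^2+|S|+|E|\le C(1+\zeta_+^2+\zeta_-^2)$ form a compact metrisable space in the weak topology of $L^1$. In this space $\partial_tz$ is bounded in $L^\infty_tH^{-3}_x$, so convergence implies convergence of $z$ in $C_w$. Thus the data and the numbers $\cH(B(t))$ pass to the limit.

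Let $X_0$ be the set of relaxed solutions $V$ with the data and the magnetic helicity of $\bar V$ such that, on some open subset of $Q$ of full measure, $(u,S)$ is continuous, $(B,E)$ is locally constant and $(y,V(y))\in\cU$. Let $X$ be its weak closure.

If two relaxed solutions differ only on a compact subset of $Q$ near which both are bounded, they have the same data and the same magnetic helicity. To see this, mollify both, subtract the identities \eqref{e:dH} and pass to the limit. By the previous paragraphs this extends to countably many such modifications on disjoint sets.

\begin{proposition}\label{p:start}
$\bar V\in X$.
\end{proposition}

\begin{proof}
In case (i), cover almost all of $Q$ by disjoint cubes compactly contained in $Q$, on each of which $\zeta=\min\{\zeta_+,\zeta_-\}$ varies by at most a factor of $2$. In each cube put $\lambda=M_0^{-1/2}\sup\zeta$, and cover almost all of the cube by small disjoint boxes as in Remark \ref{r:box}. Theorem \ref{t:Far} gives fields with $|B|\le C\lambda$ and $|E|\le C\lambda^2$. Keep $\bar u$ and $\bar S$. Then $|u\pm B|+15D^{1/2}\le C\lambda<\zeta$ if $M_0$ is large.

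In case (ii), let $y_0\in Q$. On all small cubes centred at $y_0$ we can replace $\bar\omega$ by a piecewise constant form of square zero, with the same boundary values, which is uniformly close to $\bar\omega(y_0)$. If $\bar\omega(y_0)=0$, this follows from Theorem \ref{t:Far}. Otherwise $\bar\omega$ has constant rank two near $y_0$, and it follows from Darboux's theorem and Lemma \ref{l:Clebsch}. The graph stays in the open set $\cO$. By Vitali's theorem, disjoint cubes of this kind cover almost all of $Q$.

In both cases we obtain elements of $X_0$ with the same mean as $\bar V$ on each box, by Lemma \ref{l:bv}(b). They converge weakly to $\bar V$ as the boxes shrink.
\end{proof}

\subsection{The category argument}

Let $\mathcal A,\mathcal B\subset\cU$ be open. Suppose that every point of $\mathcal A\setminus\mathcal B$ lies inside a wave segment, at fixed $y$, which is contained in $\cU$ and has its endpoints in $\mathcal B$. We claim that \emph{if the graph of $V\in X_0$ lies in $\mathcal A$ outside a set of measure less than $\eps$, then $V$ is a weak limit of elements of $X_0$ whose graphs lie in $\mathcal B$ outside a set of measure less than $\eps$.}

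Indeed, let $y_0$ lie in the open set associated with $V$, with $(y_0,V(y_0))\in\mathcal A$. On a small cube centred at $y_0$, the form $\omega$ is constant and $(u,S)$ is nearly constant. Either the graph over this cube already lies in $\mathcal B$, or we add the waves of Lemma \ref{l:wave}. By openness the graph then stays in $\cU$, and it lies in $\mathcal B$ over most of the cube. Finitely many disjoint such cubes cover all but an arbitrarily small part of the set of these $y_0$, which proves the claim.

The claim applies to the pair $(\cU,\cU^*)$: at a state with $B=0$ use the line from the proof of Lemma \ref{l:split} with $v=0$ and a small $b\perp F$. By \eqref{e:hull} and Lemma \ref{l:open}, we can then apply it to $(\cO_\eta^{(n)},\cO_\eta^{(n-1)})$, starting from a large $n$ and ending at $\cO_\eta$. Since $\zeta_\pm^2$ is integrable, every element of $X_0$ is thus a weak limit of elements of $X_0$ along which
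\[
\mathcal J(V)=\int_QJ(y,V(y))\,dy
\]
tends to zero. The functional $\mathcal J$ is nonnegative and upper semicontinuous on $X$. So the sets $\{\mathcal J<1/n\}$ are open and dense, and $\{\mathcal J=0\}$ is dense in $X$ by Baire's theorem.

Let $\mathcal J(V)=0$. Then $|u\pm B|=\zeta_\pm$ a.e. If $X_0\ni V_n\rightharpoonup V$, then $\mathcal J(V_n)\to0$, so $z_n\to z$ strongly in $L^2$. By \eqref{e:DJ}, $D(V_n)\to0$ in $L^1$. Hence $V$ is exact. With Proposition \ref{p:start} this proves Theorem \ref{t:lift}. \qed

\section{Proof of Theorem \ref{t:energy}}\label{s:energy}

To see that (a) implies (b), let $\bar z\otimes\bar z+\Gamma$ be a weak$^*$ limit of $z_k\otimes z_k$, and use \eqref{e:dH} and the weak continuity of $\cH$. For the converse we first smooth the subsolution, then convert $\Gamma$ into oscillations, and then restore $B\cdot E=0$. Each step must preserve the magnetic helicity and cost little energy.

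From now on $\|\cdot\|_q$ is the norm of $L^q_x$ or of $L^\infty_tL^q_x$. In this section $u$ and $B$ have zero mean. A solution $(B,E)$ of \eqref{e:Far} is \emph{small} if $\|B\|_2+\|E\|_1$ is small.

\begin{remark}\label{r:absorb}
The map $\cN$ has a linear right inverse $\cN^{-1}$, and $\cN(\Id)=0$. An additive error $G$ in the identity in \eqref{e:sub} can therefore be absorbed by adding $\cN^{-1}G+C(|G|^2+\eps^2)^{1/2}\Id$ to $\Gamma$. This preserves smoothness, makes $\Gamma$ positive definite, and costs at most $C(\|G\|_1+\eps)$ in energy. In particular, adding a small solution of \eqref{e:Far} to a subsolution costs little energy.
\end{remark}

\subsection{Adjusting the magnetic helicity}

Fix smooth vector fields $\alpha_0^\pm$ with disjoint compact supports in $(-1,1)^3$ and $\int\alpha_0^\pm\cdot\curl\alpha_0^\pm=\pm1$. On the cube $I(x_0,r)=x_0+(-r,r)^3$ put $\alpha^\pm(x)=r^{-1}\alpha_0^\pm((x-x_0)/r)$ and $\beta^\pm=\curl\alpha^\pm$. We call $s\beta^\pm$ a \emph{bump} of radius $r$ and coefficient $s$. Then $|\alpha^\pm|\le Cr^{-1}$, $|\beta^\pm|\le Cr^{-2}$ and
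\begin{equation}\label{e:bump}
\cH(B+s\beta^\pm)=\cH(B)+2sL^\pm\pm s^2,\qquad L^\pm=\int\alpha^\pm\cdot B.
\end{equation}
These changes are additive over bumps whose potentials have disjoint supports. For time-dependent $s$, the pair $(s\beta^\pm,-s'\alpha^\pm)$ solves \eqref{e:Far}, and at each time
\begin{equation}\label{e:bumpcost}
\|s\beta^\pm\|_2^2\le Cs^2/r,\qquad\|s'\alpha^\pm\|_1\le Cr^2|s'|.
\end{equation}

\begin{lemma}\label{l:bump}
Given $B$, a cube and $c\in\R$, some bump in that cube with $|s|\le|c|^{1/2}$ changes $\cH(B)$ by exactly $c$.
\end{lemma}

\begin{proof}
Choose in \eqref{e:bump} the sign of $c$. The equation $2sL^\pm\pm s^2=c$ has real roots whose product has modulus $|c|$.
\end{proof}

\begin{lemma}\label{l:fix}
Let $(B_n,E_n)$ be smooth solutions of \eqref{e:Far} and let $0<\ell_n\le1$. Suppose that
\[
\|E_n\|_1+\ell_n^3\bigl(\|B_n\|_\infty^2+\|E_n\|_\infty\bigr)\le C,\qquad\sup_t|\cH(B_n)-h|=o(\ell_n).
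\]
Then the magnetic helicity can be made identically $h$ by adding smooth solutions of \eqref{e:Far} which tend to zero in $L^\infty_tL^2_x\times L^\infty_tL^1_x$.
\end{lemma}

\begin{proof}
Drop the index. Let $g=h-\cH(B)$, and choose $\eps\to0$ with $|g|\le\eta:=\eps^2\ell$. Add the two bumps of radius $r=\eps\ell$ with coefficients
\[
s^+=\sqrt{(L^+)^2+2\eta+g}-L^+,\qquad s^-=\sqrt{(L^-)^2+2\eta}+L^-.
\]
By \eqref{e:bump} this changes $\cH$ by $g$. We have $|L^\pm|\le Cr^2\ell^{-3/2}$ and $|(L^\pm)'|\le Cr\ell^{-3}$, and $|g'|\le C\ell^{-3/2}$ by \eqref{e:dH}. Hence $|s^\pm|\le C\eps\ell^{1/2}$ and $|(s^\pm)'|\le C\eps^{-1}\ell^{-2}$. Both quantities in \eqref{e:bumpcost} are at most $C\eps$.
\end{proof}

\subsection{Smoothing the subsolution}

Mollification at scale $\ell$ changes $\cH$ by $O(\ell)$, which just misses the hypothesis of Lemma \ref{l:fix}. We gain what is needed by averaging over many scales.

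\begin{proposition}\label{p:smooth}
A subsolution with energy at most $e$ and constant magnetic helicity $h$ is a limit in $C_w$ of smooth subsolutions with energy at most $e+o(1)$ and magnetic helicity $h$.
\end{proposition}

\begin{proof}
Fix a large integer $k$ and let $\ell\to0$. For $1\le j\le k$ put $\ell_j=2^{-j}\ell$ and $P_j=e^{\ell_j^2\Delta}$, and let $K=\frac1k\sum_jP_j$. By Jensen's inequality $Kz$ is a subsolution with energy at most $e$. Below, $C$ is independent of $k$ and $\ell$. We have
\[
h-\cH(KB)=\frac1k\sum_jg_j,\qquad g_j=\frac1k\sum_{\min\{i,i'\}=j}\Bigl(h-\int P_iA\cdot P_{i'}B\Bigr).
\]
Put $n_j(t)=\ell_j^2\|P_jB(t)\|_\infty$. Since $h=\int A\cdot B$, Plancherel's identity and the Cauchy-Schwarz inequality give
\[
\frac{|g_j|+n_j^2}{\ell_j}\le C\sum_{\xi\ne0}\min\bigl\{\ell_j|\xi|,(\ell_j|\xi|)^{-1}\bigr\}|\hat B(\xi,t)|^2.
\]
The sum of the right side over $j$ is at most $C$. Since $E(t)$ has bounded mass, \eqref{e:Far} gives $|g_j'|\le C\ell_j^{-2}n_j$ and $|n_j'|\le C\ell_j^{-2}$. Therefore the functions
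\[
s_j^\pm=k^{-1/2}\bigl(n_j^2+\max\{\pm g_j,0\}\bigr)^{1/2}
\]
are Lipschitz, and
\[
(s_j^+)^2-(s_j^-)^2=\frac{g_j}k,\qquad\sum_j\frac{(s_j^\pm)^2}{\ell_j}\le\frac Ck,\qquad|(s_j^\pm)'|\le Ck^{-1/2}\ell_j^{-2}.
\]
Add to $KB$ the bumps with coefficients $s_j^\pm$ in disjoint cubes $I(x_j,r_j)$, where $r_j=k^{-1/2}\ell_j$. Each quantity in \eqref{e:bumpcost}, summed over $j$, is at most $Ck^{-1/2}$.

The magnetic helicity is now $h+2\sum_{j,\pm}s_j^\pm L_j^\pm$, where $L_j^\pm=\int\alpha_j^\pm\cdot KB$. We choose the centres so as to make this error small. As a function of $x_j$, $L_j^\pm$ is a convolution, so
\[
\int_{\T^3}\sup_t|L_j^\pm|\,dx_j\le\|\alpha_j^\pm\|_1\|KB\|_1+T\|\beta_j^\pm\|_1\|KE\|_1\le C\ell.
\]
We can thus pick the $x_j$ in $k$ fixed separated balls with $\sup_t|L_j^\pm|\le C_k\ell$. The error is then at most $C_k\ell^{3/2}$.

The fields obtained are smooth in $x$, and $z$ is Lipschitz in $t$. Replace each field $f(t)$ by a smooth average of $f((1-\sigma)t+\sigma t')$ over $t'\in(0,T)$, and multiply $S,E,p$ by $1-\sigma$. For $\sigma$ small in terms of $\ell$ and $k$, this changes the energy bound by $o(1)$ and $\cH$ by $o(\ell)$. The result is smooth, with $\|E\|_1\le C$ and $\|B\|_\infty^2+\|E\|_\infty\le C_k\ell^{-3}$. Apply Lemma \ref{l:fix}, absorb the errors by Remark \ref{r:absorb}, and finally let $k\to\infty$.
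\end{proof}

\subsection{Converting $\Gamma$ into oscillations}

We use concentrated shear flows as in \cite{BBV20}, in the role played by Mikado flows in \cite{DS17}. The operator $\mathcal R=(\nabla+\nabla^T-\Id\dv)\Delta^{-1}$ is a symmetric right inverse of the divergence on fields of zero mean. Both $\mathcal R$ and $\curl^{-1}$ are bounded on $L^\infty$ and compact on $L^2$.

\begin{proposition}\label{p:shear}
Let $z$ be a smooth subsolution with energy at most $e$ and constant magnetic helicity $h$. There are smooth solutions $V_k$ of \eqref{e:L}, with smooth pressure, such that
\[
z_k\to z\text{ in }C_w,\qquad\cH(B_k)\equiv h,\qquad\cE(z_k)\le e+o(1),\qquad\|D(V_k)\|_1\to0.
\]
\end{proposition}

\begin{proof}
By Remark \ref{r:absorb} we may assume $\Gamma>0$. Every positive definite matrix is interior to a simplicial cone spanned by matrices $a\otimes a$ with $a$ rational. As in \cite{Nas54}, a quadratic partition of unity then gives a finite sum
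\[
\Gamma=\sum_i\gamma_i^2\,a_i\otimes a_i,\qquad a_i=(v_i,b_i)\in\mathbb Q^6,\quad\gamma_i\in C^\infty(\T^3\times[0,T]).
\]
Choose $\xi_i\in\Z^3\setminus\{0\}$ orthogonal to $v_i$ and $b_i$. Given $\sigma>0$, choose successively smooth $1$-periodic $\Phi_i$ whose derivatives $\phi_i$ satisfy $\int_0^1\phi_i^2=1$ and $\|\phi_i\|_1(1+\sum_{j<i}\|\phi_j\|_\infty)\le\sigma$. For large integers $\lambda$ put
\[
w=\curl\sum_i\gamma_i\frac{a_i\times\xi_i}{\lambda|\xi_i|^2}\Phi_i(\lambda\xi_i\cdot x)=\sum_i\gamma_ia_i\phi_i(\lambda\xi_i\cdot x)+O(\lambda^{-1}),
\]
where $\curl$ and $\times$ act on both components. Let $W=\sum_i\gamma_i^2(\phi_i^2(\lambda\xi_i\cdot x)-1)a_i\otimes a_i$. Then
\[
\|(z+w)\otimes(z+w)-z\otimes z-\Gamma-W\|_1\le C\sigma+O(\lambda^{-1}).
\]
Add $(w,\cN(W))$ to $V$. We have $(v_i\otimes v_i-b_i\otimes b_i)\xi_i=0$ and $\xi_i\times(b_i\times v_i)=0$. So the residuals in the two evolution equations of \eqref{e:L} stay bounded as $\lambda\to\infty$, and they tend weakly to zero, uniformly in $t$. They have zero mean and the second is solenoidal. We remove them by correcting $S$ and $E$ with $\mathcal R$ and $\curl^{-1}$; the corrections are bounded and tend to zero in $L^\infty_tL^2_x$.

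The result has $\|D\|_1\le C\sigma+o(1)$, energy at most $e+C\sigma+o(1)$, and magnetic helicity $h+O(\lambda^{-1})$. Apply Lemma \ref{l:fix} with $\ell_n=1$, and then let $\sigma\to0$.
\end{proof}

\subsection{Restoring orthogonality}

At this point $\int B\cdot E\,dx=0$ at each time, but $B\cdot E$ need not vanish. We store the local changes of magnetic helicity in bumps, shrink these, and carry them across the torus until they cancel.

\begin{proposition}\label{p:orth}
Let $V$ be a smooth solution of \eqref{e:L} with constant magnetic helicity, and let $\eps>0$ be smaller than an absolute constant. There is a bounded solution $(B',E')$ of \eqref{e:Far}, smooth on an open set of full measure, with $B'\cdot E'=0$ and with $B'=B$ at $t=0,T$, such that
\[
|B'-B|^2+|E'-B'\times u|\le G,\qquad\|G\|_1\le C\eps(1+\|B\|_2^2)+C\eps^{-1}\|F\|_1.
\]
Here $G$ is bounded, and continuous off finitely many time slices, and $C$ is absolute.
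\end{proposition}

\begin{proof}
Divide $[0,T]$ into intervals of length $\tau\to0$. The constants in $O(\cdot)$ may depend on $V$ and $\eps$, whereas $C$ is absolute.

\emph{Step 1: Lagrangian coordinates.} On an interval $[t_0,t_0+\tau]$, let $X$ be the flow of $u$ starting at $t_0$, and pull $\omega$ back by $(x,t)\mapsto(X(x,t),t)$. The new fields are $(\nabla X)^{-1}B\circ X$ and $(\nabla X)^TF\circ X$, with scalar product $(B\cdot E)\circ X$. So the new magnetic field has constant helicity $h$. It stays within $O(\tau)$ of $B_0=B(t_0)$ and ends at $B_1=B_0+\curl a$, where
\[
a=-\tau F(t_0)+O(\tau^2),\qquad\nabla a=O(\tau).
\]
Since $\nabla X=\Id+O(\tau)$, it suffices to join $B_0$ to $B_1$ in time $\tau$ by a solution with $B'\cdot E'=0$, and to majorise $|B'-B_0|^2+|E'|$.

\emph{Step 2: moves.} Suppose that smooth fields $\tilde B$ and $\tilde B+\curl\tilde a$ have the same helicity, that $\tilde a$ is supported in a cube $I$ of radius $r$, and that $|\tilde B|+|\curl\tilde a|+|\tilde a|/r\le\mu$ on $I$. Interpolate linearly over a time $s$, with electric field $-\tilde a/s$. By \eqref{e:dH}, Theorem \ref{t:Far} applies on $I\times(0,s)$. It joins the two fields by an orthogonal solution with
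\[
|B'|\le C\mu,\quad|E'|\le C\mu r/s\quad\text{in }I,\qquad B'=\tilde B,\quad E'=0\quad\text{outside }I.
\]
We call this a \emph{move} of \emph{cost} $\mu r^4$. We shall pass from $B_0$ to $B_1$ in finitely many moves.

\emph{Step 3: adding $\curl a$.} Put
\[
m=(1+|B_0|^2)^{1/2},\qquad f=(\eps^4+|F(t_0)|^2)^{1/2},\qquad\ell=\frac{\tau f}{\eps m}.
\]
Choose a maximal disjoint family of cubes $I_j'=I(x_j,\ell_j/5)$, where the index denotes evaluation at $x_j$. There are $O(\tau^{-3})$ of them. As $\nabla\ell=O(\tau)$, the cubes $I_j=I(x_j,\ell_j)$ have bounded overlap and support a partition of unity $\eta_j$ with $|\nabla\eta_j|\le C/\ell_j$. For small $\tau$, $m$ and $f$ vary by at most a factor of $2$ on each $I_j$, and $a_j=\eta_ja$ satisfies
\[
|a_j|/\ell_j+|\curl a_j|\le C\eps m_j.
\]
For each $j$ in turn, add $\curl a_j$ together with a bump $b_j$ in $I_j'$ which restores the helicity, chosen by Lemma \ref{l:bump}. As long as the current field is bounded by $2m$, the change to be compensated is at most $C\eps m_j^2\ell_j^4$, so $|b_j|\le C\eps^{1/2}m_j$. The bumps are disjoint, so the field stays within $C\eps^{1/2}m$ of $B_0$, and the bound $2m$ persists for small $\eps$. The $j$th move costs at most $Cm_j\ell_j^4$. We arrive at $B_1+\sum_jb_j$.

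\emph{Step 4: removing the bumps.} The numbers $c_j=\cH(B_1+b_j)-\cH(B_1)$ sum to zero and satisfy $|c_j|\le Cm_j^2\ell_j^4=O(\tau^4)$. Reorder them so that all partial sums are $O(\tau^4)$. We use one further bump, the \emph{carrier}, of radius $\tau^3$ and initially with coefficient zero. Whenever we reposition it, we choose it anew by Lemma \ref{l:bump} so that the total helicity is $h$. The field without the carrier will always have helicity $h+O(\tau^4)$, so the coefficient is $O(\tau^2)$. For each $j$ in turn:
\begin{enumerate}
\item Take the carrier out of $I_j$, in steps of length at most $\tau^3$.
\item Repeatedly replace $b_j$ by a concentric bump of half the radius which also changes $\cH(B_1)$ by $c_j$, until the radius lies in $[\tau^3,2\tau^3)$.
\item Bring the carrier to $x_j$, in steps of length at most $\tau^3$. In one last move delete $b_j$ and choose the carrier anew.
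\end{enumerate}
At the end the carrier has coefficient zero, and the field is $B_1$.

In (2), the move at radius $r$ has $\mu=Cm_j\ell_j^2r^{-2}$, so these moves cost at most $Cm_j\ell_j^4$ for each $j$. In (1) and (3) there are altogether $O(\tau^{-6})$ moves, each with $r\sim\tau^3$ and $\mu=O(\tau^{-4})$. The total cost of Steps 3 and 4 is therefore at most
\[
C\sum_jm_j\ell_j^4+O(\tau^2)=\frac{C\tau}\eps\sum_jf_j\ell_j^3+O(\tau^2)\le C\tau\bigl(\eps^{-1}\|F\|_1+\eps\bigr).
\]

\emph{Step 5: the majorant.} Share the time $\tau$ among the moves in proportion to their costs. At each time, the bound for $|E'|$ from Step 2 then has integral at most $C(\eps^{-1}\|F\|_1+\eps)$. Also, $|B'-B_0|$ is bounded by $C\eps^{1/2}m$ plus at most three terms $\mu1_I$, which come from the current move, the shrinking bump and the carrier. Each has $r\ge\tau^3$ and $\mu=O(\tau^2r^{-2})$, so $\mu^2r^3=O(\tau)$. Replacing the indicator functions by continuous cutoffs gives $G$.
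\end{proof}

\subsection{Passing to exact solutions}

\begin{proposition}\label{p:exact}
Let $e\in C([0,T])$ and $\eps>0$. Let $V_k$ be smooth solutions of \eqref{e:L}, with smooth pressure and constant magnetic helicity, such that $\cE(z_k)\le e+o(1)$ and $\|D(V_k)\|_1\to0$. For large $k$ there are bounded weak solutions $z_k'$ with the data of $z_k$ such that $\cE(z_k')=e+\eps$ a.e.\ and $z_k'-z_k\to0$ in $C_w$.
\end{proposition}

\begin{proof}
Drop the index. Apply Proposition \ref{p:orth} with a parameter tending to zero so slowly that $\|G\|_1\to0$. The relaxed solution $V'=(u,B',S,E')$ satisfies
\[
|u\pm B'|+15D(V')^{1/2}\le Z_\pm:=|u\pm B|+G^{1/2}+15\bigl(D(V)+2|B|G^{1/2}+2G\bigr)^{1/2},
\]
and $Z_\pm-|u\pm B|\to0$ in $L^\infty_tL^2_x$. Hence $\kappa(t)=2(e(t)+\eps)-\frac12\int(Z_+^2+Z_-^2)\,dx$ is positive for large $k$. It is continuous except at finitely many times. Apply Theorem \ref{t:lift}(ii) to $V'$ with $\zeta_\pm^2=Z_\pm^2+\kappa$.
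\end{proof}

Propositions \ref{p:smooth}, \ref{p:shear} and \ref{p:exact}, with $\eps\to0$, show that (b) implies (a). This completes the proof of Theorem \ref{t:energy}.

\section{Proof of Corollaries \ref{c:closure}--\ref{c:Taylor}}\label{s:cor}

\begin{proof}[Proof of Corollary \ref{c:closure}]
Necessity follows from compensated compactness. For sufficiency we smooth $(\bar u,\bar S)$ without changing the data. Let $\delta(t)=\eps t(T-t)$. For $(v,s)$ in the unit ball of $\R^4$ put $\Phi(x,t)=(x,t)+\delta(t)(v,s)$. The pair
\[
u=\bar u\circ\Phi,\qquad S=(1+\delta's)\,\bar S\circ\Phi-\delta'(u\otimes v+v\otimes u)
\]
solves \eqref{e:mom} and has the data of $\bar u$. Its average against a mollifier in $(v,s)$ is smooth for $0<t<T$, is bounded uniformly for small $\eps$, and converges to $(\bar u,\bar S)$ in $L^1$ as $\eps\to0$. Apply Theorem \ref{t:lift}(i) with large constants $\zeta_\pm$, and take a diagonal sequence.
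\end{proof}

\begin{proof}[Proof of Corollary \ref{c:connect}]
Necessity follows from \eqref{e:L} and \eqref{e:dH}. Conversely, interpolate linearly from $z_0$ to $z_1$, with $S=-\mathcal R(u_1-u_0)/T$ and $E=-\curl^{-1}(B_1-B_0)/T$. This is a bounded solution of \eqref{e:L}. If $\int B_0=0$, then $\iint B\cdot E=0$ by \eqref{e:dH}. Otherwise we arrange this by adding a constant vector to $E$. Theorem \ref{t:Far} on the box $(0,1)^3\times(0,T)$ gives a bounded relaxed solution with the same data, and Corollary \ref{c:closure} applies.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c:sharp}]
Let $\bar B=(2\pi|h|)^{1/2}(\sin2\pi x_3,\pm\cos2\pi x_3,0)$, with the sign of $h$. Then $\cH(\bar B)=h$, and $(0,\bar B,-\bar B\otimes\bar B,0)$ is an exact solution with $p=0$. Apply Theorem \ref{t:lift}(ii) with $\zeta_\pm^2=2(e\pm w)>|\bar B|^2$. Optimality follows from $\cE\ge\pi|\cH|$ by taking $w=0$.
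\end{proof}

\begin{proof}[Proof of Corollary \ref{c:Taylor}]
Trigonometric polynomials are dense in $\{\cH=h\}$. Indeed, truncation at frequency $N$ changes $\cH$ by $o(1/N)$, and a Beltrami wave of frequency $N+1$ and amplitude $o(1)$ repairs this. Fix such a polynomial $z_0$ and $\eps>0$. Call a state \emph{reachable} if some subsolution with magnetic helicity $h$ and energy at most $\cE(z_0)+\eps$ leads to it from $z_0$. Call $(0,B_e)$ an \emph{equilibrium} if $\cH(B_e)=h$ and $\curl B_e=\lambda B_e$ for some $\lambda\in\R$. Its energy is $\lambda h/2$, so for $h=0$ the only equilibrium is $0$.

\emph{Step 1: short connections.} Let $z\in L^2_\sigma$ have helicity $h$ and lie at a small distance $\eta$ from an equilibrium $(0,B_e)$. Interpolate linearly between them in unit time, in either direction. The helicity is $h-t(1-t)\cH(B-B_e)$, which vanishes if $h=0$. If $h\ne0$, multiply the magnetic field by a factor $1+O(\eta^2)$ in $C^1[0,1]$ to make the helicity $h$. Put
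\[
p=\tfrac12|B_e|^2,\qquad S=p\,\Id-B_e\otimes B_e-\mathcal R\partial_tu,\qquad E=-\curl^{-1}\partial_tB.
\]
This solves \eqref{e:L}, stays within $O(\eta)$ of the equilibrium, has $\|D\|_1=O(\eta)$, and is smooth if $z$ is. By Remark \ref{r:absorb} it is a subsolution with energy at most $\cE(0,B_e)+O(\eta)$.

\emph{Step 2: reaching an equilibrium.} Let $z_1$ be a reachable trigonometric polynomial with $\cE(z_1)\le\cE(z_0)$. We show that some equilibrium of energy at most $\cE(z_1)$ is reachable. Let $\Pi_N$ be the projection onto solenoidal fields with frequencies at most $N$. Starting from $z_1$, solve
\[
\partial_tu+\Pi_N\dv(u\otimes u-B\otimes B)=\nu\Delta u,\qquad\partial_tB+\Pi_N\curl(B\times u)=-\nu\curl Y.
\]
Here $Y=\curl B-\lambda B$ is the part of $\curl B$ orthogonal to $B$ in $L^2$, and
\[
\nu=\frac\delta{1+\Theta},\qquad\Theta^2=\|\nabla u(t)\|_2^2+\|Y(t)\|_2^2.
\]
This is a locally Lipschitz ODE, along which $\cH\equiv h$ and $\frac d{dt}\cE=-\delta\Theta^2/(1+\Theta)$. Given $\eta>0$, we thus have $\Theta(t_N)\le\eta$ at some time $t_N$ which is bounded independently of $N$.

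Let $N\to\infty$ along a subsequence for which the times $t_N$ converge, the solutions converge in $C_w$, and their tensor squares converge weakly$^*$. The fluxes $\nu(\nabla u+\nabla u^T)$ and $\nu Y$ have $L^2$ norm at most $2\delta$. For $\delta\ll\eps$, Remark \ref{r:absorb} shows that the weak limit $z^\eta$ of the states at $t_N$ is reachable. It has $\cE(z^\eta)\le\cE(z_1)$ and $\|\nabla u^\eta\|_2\le\eta$.

Now use the identity $\|B\|_2^2-\lambda h=\int Y\cdot A$ at $t_N$. If $h=0$, it gives $\|B^\eta\|_2\le\eta$. If $h\ne0$, it bounds $\lambda$, so $\|\curl B^\eta-\lambda_\eta B^\eta\|_2\le\eta$ with $\lambda_\eta$ bounded. In both cases a subsequence of $z^\eta$ converges strongly to an equilibrium as $\eta\to0$. This equilibrium is reachable by Step 1.

\emph{Step 3: reaching $z_*=(0,B_*)$.} Suppose that the equilibrium $(0,B_e)$ just obtained is not a Taylor state. For small $s>0$, the state $(0,\cos s\,B_e+\sin s\,B_*)$ has helicity $h$ and smaller energy, and it is reachable by Step 1. Apply Step 2 to it. The energies of equilibria form a discrete set, so after finitely many repetitions we reach a Taylor state. The Taylor states of helicity $h$ form a connected sphere or a point. Hence $z_*$ is reachable, by Step 1.

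\emph{Step 4: conclusion.} Prolong the subsolution by the constant $z_*$, with $\Gamma=0$, up to a time $T$. Its energy is at most $e$ for a continuous non-increasing $e$ with $e(0)=\cE(z_0)+\eps$ and $e(T)=\cE(z_*)$. Let $V_k$ be given by Propositions \ref{p:smooth} and \ref{p:shear}. Weak convergence and the energy bound imply $z_k(T)\to z_*$ strongly. Join $z_k(T)$ to $z_*$ on $[T,T+1]$ by Step 1, and put $e=e(T)$ there. Apply Proposition \ref{p:exact} on both intervals, and continue by $z_*$ after $T+1$.

We obtain a bounded weak solution $z$ with $\cE(z(t))=e(t)+\eps$ for a.e.\ $t<T+1$. By weak continuity, $\cE(z(t))\le e(t)+\eps$ for every $t\le T+1$. For large $k$ we can choose a small time $t_0$ at which equality holds and $\int z(t_0)\cdot z_0\ge\|z_0\|_2^2-\eps$. Then $\|z(t_0)-z_0\|_2^2\le6\eps$, and $z(t_0+\cdot)$ is the required solution.
\end{proof}

\end{document}
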